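\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bla}{{\boldsymbol{\lambda}}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}
\newcommand{\bnu}{{\boldsymbol{\nu}}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\Exp}{Exp}
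\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Kac polynomials for arbitrary Cartan matrices]
{Kac polynomials for arbitrary generalized Cartan matrices:\\ positivity and root multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kac's positivity and constant term conjectures from quivers to all generalized Cartan matrices, symmetrizable or not, and prove them in this generality. The polynomials are defined by an extension of Hua's formula, and we show that their coefficients count free generators of a commutative algebra of symmetric rational functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
This paper contains two results:
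\begin{itemize}
\item
An extension of Kac's conjectures to all Kac--Moody algebras. To any generalized Cartan matrix $C$ we attach polynomials $A_\alpha(q)$, equal to the Kac polynomials when $C$ is symmetric. We prove that they have non-negative integer coefficients, are invariant under the Weyl group, and have the root multiplicities as their constant terms. This gives fermionic formulas for root and weight multiplicities with no symmetrizability assumption.
\item
A realization of the coefficients of $A_\alpha(q)$ through the free generators of a commutative shuffle algebra $\CS$, defined by explicit bounds on poles. The argument is elementary. In particular, it proves Kac's conjectures for loop-free quivers from Hua's formula without any cohomology.
\end{itemize}

Kac showed in~\cite{k1,k2} that the number of absolutely indecomposable representations of a loop-free quiver over $\BF_q$ with dimension vector $\alpha$ is a polynomial $A_\alpha(q)$. It is invariant under the Weyl group, and is nonzero exactly when $\alpha$ is a root of the associated Kac--Moody algebra. He conjectured that its coefficients are non-negative and that $A_\alpha(0)$ is the multiplicity of $\alpha$. Both statements were proved for indivisible $\alpha$ in~\cite{cbv}. For general $\alpha$, the constant term conjecture was proved in~\cite{hau} and the positivity conjecture in~\cite{hlr}, with further proofs of the latter in~\cite{dav,dgt}. For quivers with a loop at each vertex, positivity had been deduced in~\cite{moz} from the theorem of~\cite{ef}.

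These works concern quivers, and so only reach symmetric $C$. For symmetrizable $C$, the description of dimension vectors by roots extends to species~\cite{dx,hub}. For non-symmetrizable $C$, there is neither a species over a finite field nor an invariant bilinear form. The root multiplicities are still governed by the denominator identity~\cite{ku,mat}, but we know of no earlier analogue of Kac polynomials in this case.

Our definition extends the formula of Hua~\cite{hua}. For $C=(c_{ij})_{i,j\in I}$, it reads
\begin{equation}\label{eq:intro}
  \Exp\left(\frac{\sum_{\alpha}A_\alpha(q)z^\alpha}{q-1}\right)=
  \sum_{(\lambda^i)_{i\in I}}
  \frac{\prod_{i<j}\prod_{r,s}q^{\min(|c_{ji}|\lambda^i_r,\,|c_{ij}|\lambda^j_s)}}{\prod_i a_{\lambda^i}(q)}
  \prod_i z_i^{|\lambda^i|}\,,
\end{equation}
where the $\lambda^i$ are partitions and $a_\lambda(q)$ is the order of the centralizer of a nilpotent matrix of type $\lambda$ over $\BF_q$. The right-hand side counts representations of a graph over discrete valuation rings, see Remark~\ref{rem:counting}. For $C$ of finite type, its exponents are those of the fermionic formula of~\cite{kr}. For symmetrizable $C$, they also occur in the monopole formula for quivers with symmetrizers~\cite{nw}. We stress that for non-symmetric $C$ the polynomials $A_\alpha(q)$ are defined by~\eqref{eq:intro}. We make no claim about the numbers of indecomposable representations of species.

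The closest recent work is that of Muthiah and Weekes~\cite{mw}. For any quiver, they realize Hua's series through the Hilbert series of a shuffle algebra with a deformation parameter $\hbar$, by identifying that algebra with the positive part of a limit of quantized zastava spaces (see~\cite{jn} for related results in $K$-theory). They ask for an extension to quivers with symmetrizers, and explain why their method does not apply there. We do not use Coulomb branches. We work at $\hbar=0$ throughout, where symmetrizers are no longer needed.

The proof has four steps.

First, we show that~\eqref{eq:intro} is the Hilbert series of $\CS$. The upper bound comes from restricting functions to diagonals. This is the filtration technique of~\cite{fs}, used for all finite types in~\cite{ak}. The restrictions are the $\hbar=0$ form of the specializations along strings in~\cite[Appendix~B]{ft} and~\cite{mw}. The lower bound is where one might expect symmetrizability to matter. We get it from explicit elements~\eqref{eq:column element}, whose pole orders are the sizes of overlaps of intervals.

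Second, we move a subset of the variables to infinity and expand. This produces enough derivations to show that $\CS$ is a polynomial algebra, as in the Hopf--Leray theorem. Freeness was used to prove positivity of Donaldson--Thomas invariants in~\cite{ef}, and was derived from a vertex coproduct in~\cite{dm}.

Third, we identify the generators that contribute to $A_\alpha(0)$ with the logarithmic functions of~\cite{sv}. On these, the bounds on poles are equivalent to the Serre relations.

Finally, we reduce Weyl group invariance to an identity of Cohen--Lenstra type~\cite{cl}.

\subsection{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec:def} defines $A_\alpha(q)$ for any valued graph and states the main theorem.
\item Section~\ref{sec:shuffle} introduces the algebra $\CS$ and computes its Hilbert series.
\item Section~\ref{sec:pos} shows that $\CS$ is free and deduces positivity.
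\item Section~\ref{sec:const} computes the constant terms.
\item Section~\ref{sec:weyl} proves Weyl group invariance.
\item Section~\ref{sec:app} gives the multiplicity formulas and two examples.
\item Section~\ref{sec:further} lists some remaining questions.
\end{itemize}

\section{Kac polynomials of valued graphs}\label{sec:def}

\subsection{Valued graphs and Kac--Moody algebras}
A \emph{valued graph} $\Gamma$ is a finite graph with vertex set $I$, without loops but possibly with multiple edges, together with a positive integer $v_{h,i}$ for every edge $h$ and each of its two endpoints $i$. No relation among these integers is imposed. We fix a total order on $I$ and write $\BN=\{0,1,2,\dots\}$. For $i\ne j$ and $k,l\in\BN$, set
\begin{equation}\label{eq:m and c}
  m_{ij}(k,l)=\sum_{h:\,i-j}\min(v_{h,i}\,k,\ v_{h,j}\,l)\,,\qquad
  c_{ij}=-\sum_{h:\,i-j}v_{h,j}\,,\qquad c_{ii}=2\,,
\end{equation}
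where the sums run over the edges joining $i$ and $j$. Then $C=(c_{ij})$ is a generalized Cartan matrix. Every generalized Cartan matrix arises in this way: when $c_{ij}<0$, join $i$ and $j$ by one edge with $v_{h,i}=|c_{ji}|$ and $v_{h,j}=|c_{ij}|$.

Three inequalities will be used:
\begin{gather}
  m_{ij}(k+k',l+l')\geq m_{ij}(k,l)+m_{ij}(k',l')\,,\label{eq:superadd}\\
  m_{ij}(k,1)\leq |c_{ij}|\,,\label{eq:m upper}\\
  m_{ij}(k,l)\geq \min\big(|c_{ji}|k,\ |c_{ij}|l,\ k+l\big)\,.\label{eq:m lower}
\end{gather}
The first two are immediate. For the third, if every minimum in~\eqref{eq:m and c} equals its first argument, then the sum is $|c_{ji}|k$. If every one equals its second argument, then the sum is $|c_{ij}|l$. Otherwise, one edge contributes at least $k$ and another at least $l$.

Let $\{\epsilon_i\}$ be the standard basis of $\BZ^I$, and write $|\alpha|=\sum_i\alpha_i$. The Weyl group $W$ is generated by the reflections $s_i(\alpha)=\alpha-(\sum_j c_{ij}\alpha_j)\epsilon_i$. Let $\ff$ be the free complex Lie algebra on $\{e_i\}_{i\in I}$, graded by $\deg e_i=\epsilon_i$, and let $\fn$ be its quotient by the \emph{Serre relations}
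\begin{equation}\label{eq:serre}
  (\ad e_i)^{1-c_{ij}}e_j=0\qquad (i\ne j)\,.
\end{equation}
Thus $\fn$ is the positive part of the Kac--Moody algebra given by the Chevalley--Serre presentation. It surjects onto the positive part of the algebra $\fg(C)$ of~\cite{k3}, and the two agree for symmetrizable $C$ by~\cite[Theorem~9.11]{k3}. We call $\alpha$ a \emph{positive root} if $\fn_\alpha\ne0$. It is \emph{real} if it is $W$-conjugate to some $\epsilon_i$.

\subsection{The generating series}
For partitions $\lambda,\mu$, set
\[
  \langle\lambda,\mu\rangle=\sum_{r,s}\min(\lambda_r,\mu_s)\,,\qquad
  a_\lambda(q)=q^{\langle\lambda,\lambda\rangle}\prod_{k\geq1}\prod_{r=1}^{n_k(\lambda)}(1-q^{-r})\,,
\]
where $n_k(\lambda)$ is the number of parts equal to $k$. The conjugate partition is denoted by $\lambda'$. A \emph{multipartition} is a collection $\bla=(\lambda^i)_{i\in I}$ of partitions, and its size is $|\bla|=(|\lambda^i|)_{i\in I}\in\BN^I$. Define
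\begin{equation}\label{eq:H}
  m(\bla)=\sum_{i<j}\sum_{r,s}m_{ij}(\lambda^i_r,\lambda^j_s)\,,\qquad
  H(z)=\sum_{\bla}\frac{q^{m(\bla)}}{\prod_i a_{\lambda^i}(q)}\,z^{|\bla|}\ \in\ \BQ(q)[[z_i]]_{i\in I}\,.
\end{equation}
For a series $f$ without constant term, let $\Exp f=\exp\big(\sum_{n\geq1}\psi_n(f)/n\big)$, where $\psi_n(q)=q^n$ and $\psi_n(z_i)=z_i^n$. Let $\Log$ be the inverse operation.

\begin{Def}
The \emph{Kac polynomials} of $\Gamma$ are the elements $A_\alpha(q)\in\BQ(q)$, $\alpha\in\BN^I\setminus\{0\}$, given by
\begin{equation}\label{eq:def A}
  \sum_{\alpha}A_\alpha(q)z^\alpha=(q-1)\Log H(z)\,.
\end{equation}
We also set $A_{-\alpha}=A_\alpha$, and $A_\beta=0$ if $\beta\in\BZ^I$ has both positive and negative coordinates.
\end{Def}

If all $v_{h,i}$ equal $1$, then $A_\alpha(q)$ is the number of absolutely indecomposable representations of dimension $\alpha$ over $\BF_q$ of any orientation of $\Gamma$, by~\cite[Theorem~4.9]{hua}. An edge with values $(g,g)$ contributes to $H(z)$ in the same way as $g$ edges with values $(1,1)$. Hence~\eqref{eq:intro} gives the usual Kac polynomials for every symmetric $C$. Hua's theorem serves only for this comparison and is not used in the proofs.

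\begin{Rem}\label{rem:counting}
Let $\CO=\BF_q[[u]]$ and $M_\lambda=\bigoplus_r\CO/u^{\lambda_r}$. We have (see~\cite[Chapter~II, \S1]{mac}):
\begin{equation}\label{eq:hom aut}
  |\Hom(M_\lambda,M_\mu)|=q^{\langle\lambda,\mu\rangle}\,,\qquad |\Aut M_\lambda|=a_\lambda(q)\,.
\end{equation}
Let $M^{[v]}$ be the extension of scalars of $M$ along $u\mapsto u^v$, so that $M_\lambda^{[v]}\simeq M_{v\lambda}$. Orient $\Gamma$, and define a representation to be a collection of finite length $\CO$-modules $M_i$ with an $\CO$-linear map $M_i^{[v_{h,i}]}\to M_j^{[v_{h,j}]}$ for each arrow $h\colon i\to j$. By~\eqref{eq:hom aut}, the coefficient of $z^\alpha$ in $H(z)$ is the sum of $1/|\Aut|$ over the isomorphism classes of representations with length vector $\alpha$. If all values equal $1$, these are quiver representations with a nilpotent endomorphism.
\end{Rem}

\subsection{The main theorem}
The proof of the following result occupies Sections~\ref{sec:shuffle}--\ref{sec:weyl}.

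\begin{Thm}\label{thm:main}
Let $\Gamma$ be any valued graph and $\alpha\in\BN^I\setminus\{0\}$.

\noindent
(a) $A_\alpha(q)\in\BN[q]$.

\noindent
(b) $A_\alpha(0)=\dim\fn_\alpha$.

\noindent
(c) $A_{w(\alpha)}(q)=A_\alpha(q)$ for all $w\in W$.

\noindent
(d) $A_\alpha(q)\neq0$ if and only if $\alpha$ is a positive root. If $\alpha$ is real, then $A_\alpha(q)=1$.
\end{Thm}

\section{The shuffle algebra}\label{sec:shuffle}

\subsection{Pole conditions}
For $\alpha\in\BN^I$, consider the variables $x_{i,r}$ with $i\in I$ and $1\leq r\leq\alpha_i$. We call $i$ the \emph{color} of $x_{i,r}$. The group $S_\alpha=\prod_i S(\alpha_i)$ permutes the variables of each color, and $\Sym$ denotes the sum over $S_\alpha$. Set
\[
  \Delta_\alpha=\prod_{i<j}\prod_{r,s}(x_{i,r}-x_{j,s})\,,\qquad
  \CR_\alpha=\BC[\{x_{i,r}\},\Delta_\alpha^{-1}]^{S_\alpha}\,,\qquad
  \CR=\bigoplus_{\alpha\in\BN^I}\CR_\alpha\,.
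\]
For $F\in\CR_\alpha$ and $G\in\CR_\beta$, define
\begin{equation}\label{eq:product}
  (F\star G)(X)=\sum_{X=X'\sqcup X''}F(X')G(X'')\,,
\end{equation}
where $X'$ runs over the subsets of the variables with $\alpha_i$ elements of color $i$ for all $i$. This makes $\CR$ a commutative associative algebra with $\CR_0=\BC$. It is graded by $\alpha$ and by the degree of homogeneity $d\in\BZ$, and we write $\CR_{\alpha,d}$ for the bigraded components. Since there are no poles between variables of one color, such variables may be set equal.

\begin{Def}
An element $F\in\CR_\alpha$ satisfies the \emph{pole conditions} if, for all $i\ne j$, $1\leq k\leq\alpha_i$ and $1\leq l\leq\alpha_j$, the function
\begin{equation}\label{eq:pole}
  F\big|_{x_{i,1}=\dots=x_{i,k}=x,\ \ x_{j,1}=\dots=x_{j,l}=y}
\end{equation}
has a pole of order at most $m_{ij}(k,l)$ along $x=y$. Let $\CS_\alpha$ be the space of such $F$, and let $\CS=\bigoplus_\alpha\CS_\alpha$.
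\end{Def}

Each $\CS_\alpha$ is stable under simultaneous scaling and translation of the variables, and under multiplication by $S_\alpha$-invariant polynomials. Applying~\eqref{eq:superadd} to each term of~\eqref{eq:product}, we see that $\CS$ is a bigraded subalgebra of $\CR$. In the rest of this section we prove:

\begin{Thm}\label{thm:hilbert}
The spaces $\CS_{\alpha,d}$ are finite-dimensional, and they vanish for $d\ll0$ when $\alpha$ is fixed. With coefficients expanded in $q^{-1}$, we have
\[
  \sum_{\alpha,d}\dim\CS_{\alpha,d}\ q^{-d-|\alpha|}z^\alpha=H(z)\,.
\]
\end{Thm}

\subsection{Restriction to diagonals}
Let $|\bla|=\alpha$. Split the variables of color $i$ into blocks of sizes $\lambda^i_1,\lambda^i_2,\dots$, and let $\rho_\bla(F)$ be obtained from $F$ by setting all variables of the $r$-th block equal to a new variable $y_{i,r}$. Let $\Lambda_\bla$ be the ring of polynomials in the $y_{i,r}$ that are invariant under permutations of blocks of the same color and size. Both $\rho_\bla(F)$ and the function
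\begin{equation}\label{eq:Xi}
  \Xi_\bla=\frac{\prod_i\prod_{r<s}(y_{i,r}-y_{i,s})^{2\min(\lambda^i_r,\lambda^i_s)}}
  {\prod_{i<j}\prod_{r,s}(y_{i,r}-y_{j,s})^{m_{ij}(\lambda^i_r,\lambda^j_s)}}
\end{equation}
are invariant under these permutations. We write $\bmu\geq\bla$ if $|\bmu|=|\bla|$ and $\mu^i$ dominates $\lambda^i$ for every $i$.

\begin{Lem}\label{lem:divisibility}
Let $k\geq l\geq1$, and let $G$ be a symmetric polynomial in $k+l$ variables over a commutative $\BQ$-algebra. Let $G_n(x,y)$ be its value when $n$ variables equal $x$ and the others equal $y$. If $G_n=0$ for $k<n\leq k+l$, then $(x-y)^{2l}$ divides $G_k$.
\end{Lem}

\begin{proof}
As $G_n(x,y)=G_{k+l-n}(y,x)$, we also have $G_n=0$ for $0\leq n<l$. So $G_n$ vanishes for $2l$ distinct values of $n$. Write $G$ as a polynomial in the power sums and put $x=y+t$. The $d$-th power sum becomes
\[
  (k+l)y^d+n\big((y+t)^d-y^d\big)\,,
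\]
where the coefficient of $n$ is divisible by $t$. Hence the coefficient of $t^b$ in $G_n(y+t,y)$ is a polynomial in $n$ of degree at most $b$. For $b<2l$ it must vanish identically.
\end{proof}

\begin{Prop}\label{prop:upper}
If $F\in\CS_\alpha$ and $\rho_\bmu(F)=0$ for all $\bmu>\bla$, then $\rho_\bla(F)\in\Xi_\bla\Lambda_\bla$.
\end{Prop}

\begin{proof}
Take two blocks of colors $i\ne j$, and specialize them first and the other blocks afterwards. The second step does not turn any further factor of the denominator into a multiple of $y_{i,r}-y_{j,s}$. By~\eqref{eq:pole}, the denominator of $\rho_\bla(F)$ therefore divides that of $\Xi_\bla$.

Now take two blocks of one color $i$, with indices $r,s$ and sizes $k\geq l$. Choose $M$ so that $\Delta_\alpha^MF$ is a polynomial, and let $G$ be obtained from it by specializing all the other blocks. For $n>k$, replacing the parts $k,l$ of $\lambda^i$ by $n,k+l-n$ gives a multipartition $\bmu>\bla$, so $G_n=0$. By Lemma~\ref{lem:divisibility}, $(y_{i,r}-y_{i,s})^{2l}$ divides $\rho_\bla(\Delta_\alpha^MF)$, and this factor is coprime to $\rho_\bla(\Delta_\alpha)$. Thus $\rho_\bla(F)/\Xi_\bla$ is an invariant polynomial.
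\end{proof}

\subsection{Elements with prescribed restrictions}
For $v,c\geq1$, let $J^v_c=\{v(c-1)+1,\dots,vc\}$. Define
\[
  o_{ij}(c,d)=\sum_{h:\,i-j}\big|J^{v_{h,i}}_c\cap J^{v_{h,j}}_d\big|\,.
\]
For fixed $v$, the sets $J^v_c$ are disjoint and have $v$ elements. Hence, for finite sets $K,L$ of positive integers,
\begin{equation}\label{eq:overlap}
  \sum_{c\in K,\,d\in L}o_{ij}(c,d)
  =\sum_{h:\,i-j}\Big|\bigcup_{c\in K}J^{v_{h,i}}_c\cap\bigcup_{d\in L}J^{v_{h,j}}_d\Big|
  \leq m_{ij}(|K|,|L|)\,.
\end{equation}
Equality holds if $K=\{1,\dots,k\}$ and $L=\{1,\dots,l\}$.

\begin{Prop}\label{prop:lower}
For every $f\in\Lambda_\bla$ there is $F\in\CS_{|\bla|}$ such that $\rho_\bla(F)=f\,\Xi_\bla$, and $\rho_\bmu(F)=0$ unless $\bmu\leq\bla$.
\end{Prop}

\begin{proof}
Split the variables of color $i$ into \emph{columns} $X_{i,1},X_{i,2},\dots$ with $|X_{i,c}|=(\lambda^i)'_c$. Let $V(X)$ be the Vandermonde determinant of $X$. For a polynomial $\tilde f$ that is symmetric in each column, set
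\begin{equation}\label{eq:column element}
  F=\Sym\left(\tilde f\cdot
  \frac{\prod_{i,c}V(X_{i,c})^2}
  {\prod_{i<j}\prod_{c,d}\prod_{x\in X_{i,c},\,x'\in X_{j,d}}(x-x')^{o_{ij}(c,d)}}\right).
\end{equation}
No summand has a pole between variables of one color, so we may specialize term by term. A summand becomes zero if two variables of one of its columns are set equal.

Consider the substitution~\eqref{eq:pole}. In a surviving summand, the $k$ variables of color $i$ lie in $k$ distinct columns, and the $l$ variables of color $j$ lie in $l$ distinct columns. By~\eqref{eq:overlap}, the pole along $x=y$ has order at most $m_{ij}(k,l)$. Thus $F\in\CS$.

Next, suppose that a summand survives $\rho_\bmu$. Then each of its columns meets each block of $\bmu$ at most once. So, for all $i$ and $b$,
\[
  \mu^i_1+\dots+\mu^i_b\leq\sum_c\min\big((\lambda^i)'_c,b\big)=\lambda^i_1+\dots+\lambda^i_b\,,
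\]
that is, $\bmu\leq\bla$. If $\bmu=\bla$, equality for all $b$ forces the $c$-th column of color $i$ to specialize to
\[
  Y_{i,c}=\{y_{i,r}\mid\lambda^i_r\geq c\}\,.
\]
Summands with this property exist. By the equality case of~\eqref{eq:overlap}, each of them specializes to the same function $\tilde f(\{Y_{i,c}\})\,\Xi_\bla$.

Finally, $\Lambda_\bla$ is generated by the power sums of the sets $Y_{i,c}\setminus Y_{i,c+1}$. These are differences of power sums of $Y_{i,c}$ and $Y_{i,c+1}$. So every element of $\Lambda_\bla$ has the form $\tilde f(\{Y_{i,c}\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
List the multipartitions of size $\alpha$ as $\bla_1,\dots,\bla_N$, so that $\bla_a>\bla_b$ implies $a<b$. Filter $\CS_\alpha$ by the graded subspaces $\CS_\alpha^{(b)}=\bigcap_{a<b}\ker\rho_{\bla_a}$. We have $\CS_\alpha^{(1)}=\CS_\alpha$. Also $\CS_\alpha^{(N+1)}=0$, because $\rho_\bla$ is injective when all parts of $\bla$ equal $1$. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, the map $\rho_{\bla_b}$ induces an isomorphism of graded spaces
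\[
  \CS_\alpha^{(b)}/\CS_\alpha^{(b+1)}\simeq\Xi_{\bla_b}\Lambda_{\bla_b}\,.
\]
Now $\deg\Xi_\bla+|\alpha|=\sum_i\langle\lambda^i,\lambda^i\rangle-m(\bla)$, and the Hilbert series of $\Lambda_\bla$ in the variable $q^{-1}$ is $\prod_{i,k}\prod_{r=1}^{n_k(\lambda^i)}(1-q^{-r})^{-1}$. So each $\bla$ contributes exactly its term of~\eqref{eq:H}.
\end{proof}

\section{Positivity}\label{sec:pos}

Let $\CR_+=\bigoplus_{\alpha\neq0}\CR_\alpha$, and let $\CR_+^2$ be its square with respect to $\star$. Define $\CS_+$ and $\CS_+^2$ in the same way.

\subsection{Expansion at infinity}
Let $F\in\CR_{\beta+\gamma}$, and split the variables into sets $X',X''$ of sizes $\beta,\gamma$. Add $u$ to every variable of $X'$ and expand at $u=\infty$:
\[
  \delta_\beta(F)=F(X'+u,X'')\ \in\ (\CR_\beta\otimes\CR_\gamma)((u^{-1}))\,.
\]
Differences within $X'$ or within $X''$ are unchanged, and each factor $(u+x'-x'')^{-1}$ becomes a series with polynomial coefficients. We set $\delta_\beta=0$ on $\CR_\alpha$ if $\alpha-\beta\notin\BN^I$.

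\begin{Lem}\label{lem:coproduct}
(a) $\delta_\beta(F\star G)=\sum_{\beta'+\beta''=\beta}\delta_{\beta'}(F)\star\delta_{\beta''}(G)$, where $\star$ acts in each tensor factor.

\noindent
(b) If $F\in\CS_{\beta+\gamma}$, then all coefficients of $\delta_\beta(F)$ lie in $\CS_\beta\otimes\CS_\gamma$.
\end{Lem}

\begin{proof}
(a) A decomposition of $X'\sqcup X''$ as in~\eqref{eq:product} is the same as a decomposition of $X'$ together with one of $X''$.

(b) Make the substitution~\eqref{eq:pole} within $X'$ and multiply by $(x-y)^{m_{ij}(k,l)}$. This commutes with the expansion, and it turns $F$ into a fraction whose denominator has no factor $x-y$. So every coefficient of $\delta_\beta(F)$ satisfies the pole conditions in $X'$, that is, it lies in $\CS_\beta\otimes\CR_\gamma$. In the same way it lies in $\CR_\beta\otimes\CS_\gamma$. The intersection of these two spaces is $\CS_\beta\otimes\CS_\gamma$.
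\end{proof}

Let $\beta\ne0$, and let $\varphi\colon\CR_\beta\to\BC$ be a linear functional vanishing on $\CR_\beta\cap\CR_+^2$. Define $\partial_\varphi\colon\CR\to\CR$ by
\[
  \partial_\varphi(F)=\text{the coefficient of }u^0\text{ in }(\varphi\otimes1)\delta_\beta(F)\,.
\]

\begin{Lem}\label{lem:derivation}
(a) $\partial_\varphi$ is a derivation of $\CR$.

\noindent
(b) It equals $\varphi$ on $\CR_\beta$, and it vanishes on $\CR_\gamma$ if $|\gamma|\leq|\beta|$ and $\gamma\neq\beta$.

\noindent
(c) If $\varphi(\CS_\beta)=0$, then $\partial_\varphi(\CS)=0$.
\end{Lem}

\begin{proof}
In Lemma~\ref{lem:coproduct}(a), the map $\varphi\otimes1$ kills the terms with both $\beta',\beta''\ne0$. Since $\delta_0(G)=1\otimes G$ does not depend on $u$, we get (a). For $F\in\CR_\beta$, the function $F(X+u)$ is a polynomial in $u$ with constant term $F$. This gives the first claim of (b), and the second holds because $\gamma-\beta\notin\BN^I$. Part (c) follows from Lemma~\ref{lem:coproduct}(b).
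\end{proof}

\subsection{Free generators}
Choose a set $B_\CS$ of bihomogeneous elements of $\CS_+$ that projects to a basis of the image of $\CS_+$ in $\CR_+/\CR_+^2$. Extend it to a set $B$ of bihomogeneous elements of $\CR_+$ that projects to a basis of $\CR_+/\CR_+^2$. For $g\in B\cap\CR_\beta$, let $\varphi_g$ be the corresponding coordinate functional on $\CR_\beta$, and write $\partial_g=\partial_{\varphi_g}$.

\begin{Thm}\label{thm:free}
$\CR$ is the polynomial algebra on $B$, and $\CS$ is the polynomial algebra on $B_\CS$. In particular, $\CS\cap\CR_+^2=\CS_+^2$.
\end{Thm}

\begin{proof}
The set $B$ generates $\CR$, by induction on $|\alpha|$. Suppose that a nonzero polynomial $P$ in the elements of $B$ vanishes in $\CR$, and take $P$ of least total degree. Among the variables occurring in $P$, choose $g\in\CR_\beta$ with $|\beta|$ maximal. By Lemma~\ref{lem:derivation}(b), $\partial_g$ sends $g$ to $1$ and the other variables of $P$ to $0$. Hence $\partial P/\partial g$ is a nonzero relation of smaller degree, which is a contradiction.

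We prove $\CS_\alpha\subset\BC[B_\CS]$ by induction on $|\alpha|$. Let $F\in\CS_\alpha$ with $\alpha\neq0$. After subtracting a linear combination of elements of $B_\CS$, we may assume $F\in\CR_+^2$. Then $F$ is a polynomial $P$ in elements of $B\cap\CR_\gamma$ with $|\gamma|<|\alpha|$.

Suppose that $P$ involves variables from $B\setminus B_\CS$. Among those, choose $g\in\CR_\beta$ with $|\beta|$ maximal. By induction $\CS_\beta\subset\BC[B_\CS]$, so $\varphi_g(\CS_\beta)=0$. By Lemma~\ref{lem:derivation}(c), $\partial_g$ kills $F$ and all of $B_\CS$. By Lemma~\ref{lem:derivation}(b), it also kills the variables of $P$ that lie in $B\setminus B_\CS$ and differ from $g$. Thus $0=\partial_gF=\partial P/\partial g$, contrary to the algebraic independence of $B$.
\end{proof}

\subsection{Proof of positivity}
Fix $\alpha\ne0$ and put $n=|\alpha|$. Let $p$ be the mean of the $n$ variables. For a subspace $U\subset\CR_\alpha$, let $U^0$ be the space of its translation invariant elements. Then $\CR_\alpha=\CR_\alpha^0[p]$, and infinitesimal translation acts as $\partial/\partial p$. If $U$ is stable under translations and under multiplication by $p$, then
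\begin{equation}\label{eq:splitting}
  U=U^0[p]\,.
\end{equation}
Indeed, repeated differentiation shows that the leading coefficient in $p$ of any element of $U$ lies in $U^0$, and one subtracts the leading term and continues.

The spaces $\CS_\alpha$, $(\CS_+^2)_\alpha$ and $(\CR_+^2)_\alpha$ satisfy this assumption. For the last two, note that translations are automorphisms of $\star$, while multiplication by the sum of all variables is a derivation of $\star$. Define the graded spaces
\[
  P_\alpha(\CS)=\CS_\alpha^0/(\CS_+^2)_\alpha^0\,,\qquad P_\alpha(\CR)=\CR_\alpha^0/(\CR_+^2)_\alpha^0\,.
\]
By Theorem~\ref{thm:free}, the natural map between them is an embedding:
\begin{equation}\label{eq:embedding}
  P_\alpha(\CS)\hookrightarrow P_\alpha(\CR)\,.
\end{equation}

We view the linear factors $\ell$ of $\Delta_\alpha$ as the edges of a graph whose vertices are the $n$ variables.

\begin{Lem}\label{lem:trees}
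$P_\alpha(\CR)$ is spanned by the classes of $\Sym\prod_{\ell\in T}\ell^{-b_\ell}$, where $T$ is a spanning tree and all $b_\ell\geq1$. In particular, it lies in degrees $d\leq1-n$, and in degree $1-n$ it is spanned by the classes with all $b_\ell=1$.
\end{Lem}

\begin{proof}
Consider a fraction $f/\prod_\ell\ell^{b_\ell}$ with $f$ a polynomial, and order the factors $\ell$. Suppose that $T=\{\ell\mid b_\ell>0\}$ contains a cycle, and let $\ell_0$ be the first edge of that cycle. Multiply the fraction by $1=\sum\pm\ell/\ell_0$, the sum being over the other edges of the cycle. In each new term the vector $(b_\ell)$ is lexicographically larger and has the same sum. After finitely many steps we therefore reach fractions for which $T$ is a forest.

If $T$ does not connect all the variables, expand $f$ into monomials. Each term is a product of functions of two complementary nonempty sets of variables, so its symmetrization lies in $\CR_+^2$.

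If $T$ is a spanning tree, expand $f$ into monomials in the coordinates $p$ and $\{\ell\}_{\ell\in T}$. A term in which some pole cancels completely is covered by the previous case. The other terms have the form $p^c\prod_{\ell\in T}\ell^{-b_\ell}$ with all $b_\ell\geq1$. So the symmetrizations of such terms span $\CR_\alpha$ modulo $\CR_+^2$. By~\eqref{eq:splitting}, we may now take the coefficient of $p^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Theorems~\ref{thm:hilbert} and~\ref{thm:free},
\[
  \Log H(z)=\sum_{\alpha,d}\dim(\CS_+/\CS_+^2)_{\alpha,d}\ q^{-d-|\alpha|}z^\alpha\,.
\]
By~\eqref{eq:splitting}, $(\CS_+/\CS_+^2)_\alpha=P_\alpha(\CS)[p]$, and the variable $p$ contributes the factor $q/(q-1)$. Comparing with~\eqref{eq:def A}, we obtain
\begin{equation}\label{eq:A as dimension}
  A_\alpha(q)=\sum_{d}\dim P_\alpha(\CS)_d\ q^{1-|\alpha|-d}\,.
\end{equation}
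The degrees $d$ that occur are bounded below by Theorem~\ref{thm:hilbert}. They are at most $1-|\alpha|$ by~\eqref{eq:embedding} and Lemma~\ref{lem:trees}. Hence $A_\alpha(q)\in\BN[q]$.
\end{proof}

Since $\CR$ depends only on $I$, formulas~\eqref{eq:embedding} and~\eqref{eq:A as dimension} also give:

\begin{Cor}\label{cor:monotone}
Let $\Gamma,\Gamma'$ be valued graphs on the same vertex set, with $m_{ij}(k,l)\leq m'_{ij}(k,l)$ for all $i\neq j$ and all $k,l$. Then $A'_\alpha(q)-A_\alpha(q)\in\BN[q]$ for all $\alpha$.
\end{Cor}

\section{The constant term}\label{sec:const}

We keep $n=|\alpha|$. By~\eqref{eq:A as dimension}, $A_\alpha(0)=\dim P_\alpha(\CS)_{1-n}$. We first identify $P_\alpha(\CR)_{1-n}$ with $\ff_\alpha^*$, and then determine the image of~\eqref{eq:embedding}.

\subsection{Logarithmic functions}
The material of this subsection is a form of the construction in~\cite{sv}, and we include the proofs. For $\xi_1,\dots,\xi_n\in\ff$, define a rational function with values in $U(\ff)$:
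\begin{equation}\label{eq:Omega}
  \Omega(\xi;x)=\sum_{\sigma\in S(n)}
  \frac{\xi_{\sigma(1)}\cdots\xi_{\sigma(n)}}{(x_{\sigma(1)}-x_{\sigma(2)})\cdots(x_{\sigma(n-1)}-x_{\sigma(n)})}\,.
\end{equation}
The scalar fractions in this sum will be called \emph{chains}.

\begin{Lem}\label{lem:residue}
The poles of $\Omega(\xi;x)$ are simple. Its residue in $x_r$ at $x_r=x_s$ is the function $\Omega$ of $n-1$ arguments obtained by deleting $(\xi_r,x_r)$ and replacing $\xi_s$ with $[\xi_r,\xi_s]$. Moreover, $\Omega(\xi;x)$ takes values in $\ff$.
\end{Lem}

\begin{proof}
Only the orderings in which $r$ and $s$ are adjacent have a pole at $x_r=x_s$. Their residues contain $\xi_r\xi_s$ if $r$ comes first, and $-\xi_s\xi_r$ otherwise. This proves the residue formula. For $n\geq2$, the function $\Omega$ vanishes at $x_1=\infty$, so it equals $\sum_{s>1}(x_1-x_s)^{-1}\Res_{x_1=x_s}\Omega$. The last claim follows by induction on $n$.
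\end{proof}

Let $\Omega_\alpha$ be the function~\eqref{eq:Omega} of the variables $x_{i,r}$, with $e_i$ attached to each variable of color $i$. It is $S_\alpha$-invariant and takes values in $\ff_\alpha$. It has no poles between variables of one color, since $[e_i,e_i]=0$. So we obtain a linear map
\[
  \theta\colon\ff_\alpha^*\longrightarrow\CR^0_{\alpha,1-n}\,,\qquad \theta(\phi)=\phi(\Omega_\alpha)\,.
\]

Given a word $\bi=(i_1,\dots,i_n)$ of weight $\alpha$, name the variables $x_1,\dots,x_n$ so that $x_r$ has color $i_r$. Set
\[
  \Res_\bi=\Res_{x_1=x_n}\circ\cdots\circ\Res_{x_{n-1}=x_n}\,.
\]
Then
\begin{equation}\label{eq:iterated}
  \Res_\bi\theta(\phi)=\phi\big([e_{i_1},[e_{i_2},\dots,[e_{i_{n-1}},e_{i_n}]\dots]]\big)\,,\qquad
  \Res_\bi\big((\CR_+^2)_\alpha\big)=0\,.
\end{equation}
The first equality follows from Lemma~\ref{lem:residue}. For the second, consider a product $F(X')G(X'')$ with $x_n\in X''$, and let $r$ be the largest index with $x_r\in X'$. The residues in $x_{n-1},\dots,x_{r+1}$ affect only $G$, and the result has no pole at $x_r=x_n$.

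\begin{Prop}\label{prop:free lie}
The map $\theta$ induces an isomorphism $\ff_\alpha^*\simeq P_\alpha(\CR)_{1-n}$.
\end{Prop}

\begin{proof}
The brackets in~\eqref{eq:iterated} span $\ff_\alpha$, so the induced map is injective.

To prove surjectivity, we first show that $\prod_{\ell\in T}\ell^{-1}$ is a linear combination of chains for every spanning tree $T$. Inserting a new variable $x$ into a chain between consecutive variables $x',x''$ multiplies the chain by $\frac1{x-x''}-\frac1{x-x'}$. Inserting it before the first variable $x''$ multiplies the chain by $\frac1{x-x''}$. Hence the sum of all insertions in positions preceding a given variable $y$ multiplies the chain by $\frac1{x-y}$. The claim follows by induction, removing a leaf of $T$.

The symmetrization of a chain with colors $i_1,\dots,i_n$ is the coefficient of the word $e_{i_1}\cdots e_{i_n}$ in $\Omega_\alpha$, so it lies in the image of $\theta$. It remains to apply Lemma~\ref{lem:trees}.
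\end{proof}

\subsection{Pole conditions and Serre relations}
Fix $i\ne j$, variables $x_1,\dots,x_k$ of color $i$, and a variable $y$ of color $j$. Any $F\in\CR_\alpha$ expands as a Laurent series in $u_r=x_r-y$, $1\leq r\leq k$, with exponents bounded below. Its coefficients are rational functions of $y$ and the remaining variables. The residue at $x_r=y$ is the coefficient of $u_r^{-1}$.

\begin{Lem}\label{lem:pole to serre}
If $F\in\CS_\alpha$ and $k=1-c_{ij}$, then the coefficient of $(u_1\cdots u_k)^{-1}$ in $F$ is zero.
\end{Lem}

\begin{proof}
For $K\subset\{1,\dots,k\}$, let $F_K$ be the sum of those terms of $F$ in which $u_r$ has non-negative exponent for all $r\in K$. Put $u_r=u$ for $r\notin K$. By~\eqref{eq:pole} and~\eqref{eq:m upper}, all exponents of $u$ in $F$ are then at least $c_{ij}$. The same holds for $F_K$, since selecting terms by the exponents of $\{u_r\}_{r\in K}$ commutes with this substitution. As those exponents are non-negative, $F_K(u,\dots,u)$ also has all exponents at least $c_{ij}=1-k$.

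By inclusion-exclusion, $F^-=\sum_K(-1)^{|K|}F_K$ is the sum of the terms of $F$ in which all $k$ exponents are negative. We have shown that the coefficient of $u^{-k}$ in $F^-(u,\dots,u)$ is zero. The only monomial contributing to it is $(u_1\cdots u_k)^{-1}$.
\end{proof}

We regard $\fn_\alpha^*$ as the subspace of $\ff_\alpha^*$ annihilating the ideal of Serre relations.

\begin{Lem}\label{lem:serre to pole}
If $\phi\in\fn_\alpha^*$, then $\theta(\phi)\in\CS_\alpha$.
\end{Lem}

\begin{proof}
Let $F=\theta(\phi)$, and let $b$ be the order of the pole of~\eqref{eq:pole} along $x=y$. By~\eqref{eq:m lower}, it is enough to bound $b$ by each of $|c_{ij}|l$, $|c_{ji}|k$ and $k+l$.

Fix $s\leq l$ and expand $F$ in $u_r=x_{i,r}-x_{j,s}$, $1\leq r\leq k$. All exponents are at least $-1$. By Lemma~\ref{lem:residue} and~\eqref{eq:serre}, the iterated residue in any $1-c_{ij}$ of the $u_r$ vanishes. So no monomial has more than $|c_{ij}|$ negative exponents. After setting $x_{i,1}=\dots=x_{i,k}=x$, the pole along each $x=x_{j,s}$ thus has order at most $|c_{ij}|$. Setting $x_{j,1}=\dots=x_{j,l}=y$ gives $b\leq|c_{ij}|l$. Exchanging $i$ and $j$ gives $b\leq|c_{ji}|k$.

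For the last bound, substitute $x_{i,r}=y+t w_r$ for $r\leq k$ and $x_{j,s}=y+t w'_s$ for $s\leq l$. A chain has at most $k+l-1$ factors joining two of these variables. So $F$ has a pole of order at most $k+l-1$ at $t=0$. The coefficients of its Laurent expansion in $t$ are regular at $w_r=1$, $w'_s=0$, because $F\in\CR_\alpha$. This specialization gives $b\leq k+l-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By~\eqref{eq:embedding} and Proposition~\ref{prop:free lie}, $P_\alpha(\CS)_{1-n}$ is identified with
\[
  \{\phi\in\ff_\alpha^*\mid\theta(\phi)\in\CS_\alpha^0+(\CR_+^2)_\alpha^0\}\,.
\]
This space contains $\fn_\alpha^*$ by Lemma~\ref{lem:serre to pole}. Conversely, let $\phi$ belong to it. The degree $\alpha$ part of the Serre ideal is spanned by the brackets in~\eqref{eq:iterated} whose word $\bi$ ends with $1-c_{ij}$ letters $i$ followed by one letter $j$, for some $i\neq j$. For such $\bi$, the map $\Res_\bi$ kills $\CS_\alpha$ by Lemma~\ref{lem:pole to serre}, and it kills $(\CR_+^2)_\alpha$ by~\eqref{eq:iterated}. So $\phi$ vanishes on these brackets, and $\phi\in\fn_\alpha^*$. Hence $A_\alpha(0)=\dim\fn_\alpha$.
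\end{proof}

\section{Weyl group invariance}\label{sec:weyl}

\subsection{The rank one identity}
For a partition $\nu$ and a single variable $z$, define $G_\nu(z)\in\BQ(q)[[z]]$ by
\begin{equation}\label{eq:G}
  \sum_\lambda\frac{q^{\langle\lambda,\nu\rangle}}{a_\lambda(q)}\,z^{|\lambda|}
  =G_\nu(z)\sum_\lambda\frac{z^{|\lambda|}}{a_\lambda(q)}\,.
\end{equation}
The next lemma is a standard computation of Cohen--Lenstra type, cf.~\cite{cl}. We use the notation of Remark~\ref{rem:counting}.

\begin{Lem}\label{lem:rank one}
For a prime power $q$, the coefficient of $z^k$ in $G_\nu(z)$ is the number of submodules of length $k$ in $M_\nu$. Consequently, $G_\nu(z)$ is a polynomial in $z$ and $G_\nu(z)=z^{|\nu|}G_\nu(z^{-1})$.
\end{Lem}

\begin{proof}
By~\eqref{eq:hom aut}, the left-hand side of~\eqref{eq:G} is the sum of $z^{\operatorname{length}M}/|\Aut(M,\pi)|$ over the isomorphism classes of pairs $(M,\pi\colon M\to M_\nu)$. Fix the image $N\subset M_\nu$ of $\pi$ and the isomorphism class $K$ of its kernel. The corresponding pairs are classified by the orbits of $\Aut K$ on $\Ext^1(N,K)$. The automorphism group of a pair is an extension of the stabilizer in $\Aut K$ by $\Hom(N,K)$. So these pairs contribute
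\[
  \frac{|\Ext^1(N,K)|}{|\Hom(N,K)|\,|\Aut K|}\ z^{\operatorname{length}N+\operatorname{length}K}\,.
\]
A resolution $0\to\CO^r\to\CO^r\to N\to0$ shows that $|\Ext^1(N,K)|=|\Hom(N,K)|$. Summing over $N$ and $K$ proves the first claim.

Since $M_\nu$ is self-dual, it has as many submodules of length $k$ as of length $|\nu|-k$. So the last claim holds for all prime powers, and therefore identically in $q$.
\end{proof}

\subsection{End of the proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Fix $i\in I$, and fix the partitions $\lambda^j$ for $j\neq i$. The function
\[
  g(k)=\sum_{j\ne i}\sum_s m_{ij}(k,\lambda^j_s)\qquad(k\in\BN)
\]
is integer-valued, non-decreasing and concave. It vanishes at $0$ and equals $\sum_{j\ne i}|c_{ij}|\,|\lambda^j|$ for large $k$. Hence $\nu'_k=g(k)-g(k-1)$ defines a partition $\nu$ with
\[
  g(k)=\sum_s\min(k,\nu_s)\,,\qquad |\nu|=\sum_{j\ne i}|c_{ij}|\,|\lambda^j|\,.
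\]
The part of $m(\bla)$ that depends on $\lambda^i$ is therefore $\langle\lambda^i,\nu\rangle$.

Let $H_i$ be obtained from $H$ by setting $z_j=0$ for $j\ne i$. Summing over $\lambda^i$ in~\eqref{eq:H}, we find that $H/H_i$ is a sum of the terms
\[
  G_\nu(z_i)\prod_{j\ne i}z_j^{|\lambda^j|}
\]
with coefficients in $\BQ(q)$. By Lemma~\ref{lem:rank one}, each such term is a polynomial fixed by the substitution $z^\alpha\mapsto z^{s_i(\alpha)}$. Also, $H/H_i$ is congruent to $1$ modulo the variables $z_j$, $j\ne i$. The substitution is an automorphism of $\BQ(q)[z_i^{\pm1}][[z_j]]_{j\ne i}$ that commutes with all $\psi_n$. So it fixes
\[
  (q-1)\Log(H/H_i)=\sum_{\alpha\in\BN^I\setminus\BN\epsilon_i}A_\alpha(q)z^\alpha\,.
\]
This says that $A_{s_i(\alpha)}=A_\alpha$ for $\alpha\in\BN^I\setminus\BN\epsilon_i$, both sides being zero if $s_i(\alpha)\notin\BN^I$. For all other nonzero $\alpha\in\BZ^I$, the equality then follows from our conventions on signs.
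\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(d)]
By~\eqref{eq:A as dimension} and Lemma~\ref{lem:trees}, we have $A_{\epsilon_i}=1$ and $A_{k\epsilon_i}=0$ for $k\geq2$. By (c), $A_\alpha=1$ for real $\alpha$. By (b), $A_\alpha\ne0$ for every positive root.

Conversely, let $A_\alpha\neq0$. We show by induction on $|\alpha|$ that $\alpha$ is a root of $\fg(C)$, which implies $\fn_\alpha\ne0$. We may assume that $\alpha$ is not a multiple of any $\epsilon_i$. If $\sum_jc_{ij}\alpha_j>0$ for some $i$, then by (c) the induction hypothesis applies to $s_i(\alpha)$, and the roots of $\fg(C)$ are $W$-stable.

Otherwise, $\sum_jc_{ij}\alpha_j\leq0$ for all $i$. The support of $\alpha$ is connected. Indeed, $A_\alpha$ depends only on the full subgraph on this support, and for a disconnected graph $\Log H$ is the sum of the series of the components. A nonzero vector in $\BN^I$ with these two properties is a root of $\fg(C)$ by~\cite[Theorem~5.4]{k3}, which holds for every generalized Cartan matrix.
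\end{proof}

\section{Multiplicity formulas}\label{sec:app}

\subsection{Roots and weights}
Parts (a) and (b) of Theorem~\ref{thm:main} allow us to set $q=0$ in the exponentiated form of~\eqref{eq:def A}. This gives:

\begin{Cor}
For every valued graph, the coefficients of $H(z)$ are regular at $q=0$, and
\[
  H(z)\big|_{q=0}=\prod_{\alpha}(1-z^\alpha)^{\dim\fn_\alpha}\,.
\]
\end{Cor}

For a multipartition $\bnu$, define
\[
  H_\bnu(z)=\sum_\bla\frac{q^{m(\bla)+\sum_i\langle\lambda^i,\nu^i\rangle}}{\prod_ia_{\lambda^i}(q)}\,z^{|\bla|}\,,\qquad
  L(\bnu)=U(\fn)\Big/\sum_iU(\fn)\,e_i^{|\nu^i|+1}\,.
\]
Let $\omega$ be a dominant weight whose value on the $i$-th simple coroot is $|\nu^i|$. Then $\dim L(\bnu)_\alpha$ is the multiplicity of the weight $\omega-\alpha$ in the maximal integrable module of highest weight $\omega$.

\begin{Cor}\label{cor:weights}
The series $H_\bnu(z)/H(z)$ has coefficients in $\BN[q]$. Its value at $q=0$ is $\sum_\alpha\dim L(\bnu)_\alpha\,z^\alpha$.
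\end{Cor}

\begin{proof}
We replace the framing by an extra vertex, as in~\cite{cb}. Add a vertex $\infty$ to $\Gamma$. For each part $\nu^i_s$, add an edge $h$ between $i$ and $\infty$ with $v_{h,i}=1$ and $v_{h,\infty}=\nu^i_s$. Mark the objects attached to the new graph by a hat. The coefficient of $z_\infty$ in $\widehat H$ is $H_\bnu/(q-1)$, so
\[
  H_\bnu(z)/H(z)=\sum_{\alpha\in\BN^I}\widehat A_{\alpha+\epsilon_\infty}(q)\,z^\alpha\,.
\]
The part of $\widehat\ff$ of degree one in $e_\infty$ is the free $U(\ff)$-module on $e_\infty$. The relations of $\fn$ reduce it to $U(\fn)$. The Serre relations of degree one in $e_\infty$ are $(\ad e_i)^{|\nu^i|+1}e_\infty=0$. Hence $\widehat\fn_{\alpha+\epsilon_\infty}\simeq L(\bnu)_\alpha$, and Theorem~\ref{thm:main}(a,b) applies.
\end{proof}

\begin{Rem}
For quivers, and for $\bnu$ with all parts equal to $1$, Corollary~\ref{cor:weights} is due to~\cite{hau}, where the coefficients are Betti numbers of quiver varieties.
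\end{Rem}

\subsection{Examples}
In both examples, $\Gamma$ is the graph with single edges attached to $C$.

\medskip
\noindent
$\bullet$ \emph{Example 1.}
Let $I=\{1,2\}$, $c_{21}=-a$ and $c_{12}=-b$. By the proof of Theorem~\ref{thm:main}(c),
\[
  \sum_k A_{(k,1)}(q)z^k=G_\nu(z)\,,\qquad \nu'_k=\min(ak,b)-\min(a(k-1),b)\,.
\]
If $a=b$, then $\nu=(1^b)$, and we recover the Gaussian binomial coefficients. If $a=1$, then $\nu=(b)$, so $A_{(k,1)}=1$ for $0\leq k\leq b$. For $a=1$ and $b=4$, the root $(2,1)$ is imaginary. So, in contrast with quivers, $A_\alpha=1$ does not imply that $\alpha$ is real.

\medskip
\noindent
$\bullet$ \emph{Example 2.}
The matrix
\[
  C=\begin{pmatrix}2&-3&-2\\-1&2&-1\\-1&-1&2\end{pmatrix}
\]
is not symmetrizable, since $c_{12}c_{23}c_{31}\ne c_{21}c_{32}c_{13}$. Modulo $z_2^2$ and $z_3^2$, we have
\[
  H/H_1=1+\frac{G_{(3)}(z_1)\,z_2+G_{(2)}(z_1)\,z_3}{q-1}+\frac{q\,G_{(3,2)}(z_1)}{(q-1)^2}\,z_2z_3\,.
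\]
Counting submodules by Lemma~\ref{lem:rank one}, we find
\[
  \sum_kA_{(k,1,1)}(q)z^k=\frac{q\,G_{(3,2)}-G_{(3)}G_{(2)}}{q-1}
  =(1+z^5)+(q+2)(z+z^4)+(q^2+2q+3)(z^2+z^3)\,.
\]
The constant terms $1,2,3,3,2,1$ are the weight multiplicities of the $\mathfrak{sl}_2$-module $\BC^4\otimes\BC^3\simeq\bigoplus_k\fn_{(k,1,1)}$.

\section{Further directions}\label{sec:further}

\subsection{Degrees}
For a quiver and a root $\alpha$, the degree of $A_\alpha(q)$ is $1-\frac12(\alpha,\alpha)$. By Theorem~\ref{thm:main}, $\deg A_\alpha$ is a $W$-invariant function on the roots even when there is no invariant bilinear form. We do not know a closed formula for it.

\subsection{Geometry}
For a quiver and indivisible $\alpha$, the coefficients of $A_\alpha(q)$ are the Betti numbers of a smooth variety~\cite{cbv}. It would be interesting to find varieties whose cohomology is given by the spaces $P_\alpha(\CS)$ for a general valued graph.

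\end{document}
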